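\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}

\title[Rigidity of asymptotically hyperbolic surfaces]{Boundary and scattering rigidity of asymptotically hyperbolic surfaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that asymptotically hyperbolic surfaces with no conjugate points and a hyperbolic (possibly empty) trapped set are determined by their renormalized marked boundary distance, whatever the sign of the curvature. When the geodesic flow is Anosov, the scattering map alone, with neither lengths nor marking, determines the surface. As a consequence, compact surfaces of Anosov type are lens rigid.
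\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\ov M$ be a smooth compact connected surface, orientable or not, with interior $M$ and non-empty boundary $\partial M$. A metric $g$ on $M$ is \textit{asymptotically hyperbolic} if, for a boundary defining function $\rho$, the metric $\rho^2g$ is smooth on $\ov M$ and $|d\rho|_{\rho^2g}=1$ on $\partial M$. The choice of a metric $h$ on $\partial M$, called a \textit{conformal representative}, singles out a function $\rho$ and a collar in which
\begin{equation}\label{eq:normal}
g=\frac{d\rho^2+h_\rho}{\rho^2},\qquad h_0=h.
\end{equation}
Denote by $\wt M$ the universal cover and by $\partial\wt M$ the preimage of $\partial M$. For $x\in\partial\wt M$, let $x_\eps$ be the point with coordinates $(\eps,x)$. The \textit{renormalized marked boundary distance} is
\[
D(x,y):=\lim_{\eps\to0}\big(d(x_\eps,y_\eps)+2\log\eps\big),\qquad x\neq y\in\partial\wt M.
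\]
In negative curvature this is the function studied by Lefeuvre \cite{Le}, who proved that it determines the metric. We begin with the disk, where we remove the curvature assumption altogether. Following \cite{GGSU}, a metric is \textit{simple} if it is non-trapping and no non-zero Jacobi field tends to $0$ at both ends of a geodesic.

\begin{theo}\label{th:disk}
Let $g_1,g_2$ be asymptotically hyperbolic metrics on a simply connected surface $M$, with $D_1=D_2$ for some conformal representatives. Suppose either that neither metric has conjugate points, or that $g_1$ is simple (and $g_2$ is arbitrary). Then $\Phi^*g_2=g_1$ for a smooth diffeomorphism $\Phi$ of $\ov M$ fixing $\partial M$ pointwise.
\end{theo}

In the presence of topology some geodesics never leave a compact set. They form the \textit{trapped set}, which we require to be a hyperbolic set for the geodesic flow. The empty set is allowed.

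\begin{theo}\label{th:marked}
Let $g_1,g_2$ be asymptotically hyperbolic metrics on a surface $M$, with no conjugate points and hyperbolic trapped sets. If $D_1=D_2$ for some conformal representatives, then $\Phi^*g_2=g_1$ for a smooth diffeomorphism $\Phi$ of $\ov M$ which fixes $\partial M$ pointwise and is homotopic to the identity relative to $\partial M$.
\end{theo}

Much less data is in fact needed. Along a geodesic coming from $\partial M$ or going to $\partial M$, the unit covector is asymptotic to $\pm d\rho/\rho+\eta\,dy$. This defines an incoming datum $(y_-,\eta_-)$ and an outgoing datum $(y_+,\eta_+)$ in $T^*\partial M$. The \textit{scattering map} is $S:(y_-,\eta_-)\mapsto(y_+,\eta_+)$; it is defined on the set of incoming data whose geodesic escapes, and records neither lengths nor homotopy classes. We call $g$ \textit{Anosov} if it has no conjugate points and no geodesic carries a non-zero bounded normal Jacobi field; this is Eberlein's criterion \cite{Eb} for uniform hyperbolicity. Negatively curved metrics and simple metrics are Anosov.

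\begin{theo}\label{th:scat}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be Anosov asymptotically hyperbolic surfaces with the same boundary and the same conformal representative. If $S_1=S_2$, then there is a smooth diffeomorphism $\Phi:\ov M_1\to\ov M_2$, equal to the identity on the boundary, such that $\Phi^*g_2=g_1$.
\end{theo}

Here the surfaces are not assumed to be diffeomorphic. The theorem has a consequence in the compact setting. A compact surface is of \textit{Anosov type} if it has strictly convex boundary, no conjugate points and a hyperbolic trapped set.

\begin{coro}\label{cor}
Two compact connected surfaces of Anosov type with the same Riemannian boundary and the same scattering map are isometric, by a map equal to the identity on the boundary.
\end{coro}

This proves in dimension two the lens rigidity conjecture of Ceki\'c, Guillarmou and Lefeuvre \cite{CGL}, without using the lengths. To our knowledge, Theorem \ref{th:scat} and Corollary \ref{cor} are new even in negative curvature. We have not been able to remove the hyperbolicity assumptions: whether Theorem \ref{th:marked} holds for all surfaces without conjugate points, and Theorem \ref{th:scat} under the hypotheses of Theorem \ref{th:marked}, is left open.

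The asymptotically hyperbolic problem was posed by Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU}, who proved boundary determination and deformation rigidity. Besides \cite{Le}, global results were known for real-analytic metrics \cite{GGSU,GGJ} and, by Humbert and Mu\~noz-Thon \cite{HM}, within a conformal class of simple or negatively curved metrics. The compact counterparts of Theorems \ref{th:disk} and \ref{th:marked} are due to Pestov and Uhlmann \cite{PU} and to Erchenko and Lefeuvre \cite{EL}; see also \cite{GM}. For unmarked data on compact surfaces with trapping, Guillarmou \cite{Gu} recovered the conformal class, Croke and Herreros \cite{CH} treated negatively curved cylinders, and \cite{CGL} proved local rigidity. Alexakis and Lassas \cite{AL} recently established lens rigidity of non-trapping surfaces with convex boundary, and rigidity up to the outermost trapped geodesics in general.

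\subsection{Outline of the proof}

Section \ref{sec:geo} shows that $D$ determines the scattering map and gives a lower bound for the index form. As in \cite{Le}, we then work on the domains $\{\rho\geq\eps\}$, near whose boundary the two metrics agree up to $\OO(\eps^\infty)$. Any loss polynomial in $1/\eps$ is therefore harmless.

Section \ref{sec:hol} extends holomorphic functions and $1$-forms to fiberwise holomorphic first integrals of the flow, with polynomial bounds. The use of such first integrals comes from \cite{PU,PSU,Gu}. The bounds rest on a version of Mukhometov's identity \cite{Mu} that converges in spite of trapping. In Section \ref{sec:conf} we multiply a first integral of $g_1$ by one of $g_2$. The flux of the product vanishes, and this yields a conformal map.

Section \ref{sec:mark} recovers the marking from the scattering map. The data give $C^1$ maps between the circles at infinity, which must coincide because they respect a porous set. The principle that porous sets have few $C^1$ symmetries is taken from Funar and Neretin \cite{FN}. In Section \ref{sec:end} we control the homotopy class of the conformal map with finite covers, an idea of \cite{GLP}, and its conformal factor with Croke's argument \cite{Cr,HM}.

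\section{Geometric preliminaries}\label{sec:geo}

\subsection{Geodesics near the boundary}

We write $K$ for the curvature, $\varphi_t$ for the geodesic flow on the unit tangent bundle $SM$, $X$ for its generator, $\Gamma$ for the deck group, and $M_\eps:=\{\rho\geq\eps\}$. The surface has bounded geometry, and $K\to-1$ at $\partial M$. The \textit{renormalized length} $L$ of a curve joining two boundary points is the limit of its length in $M_\eps$ plus $2\log\eps$. We use the following results from \cite[Sections 2 and 4]{GGSU}.

\begin{itemize}
\item[(G1)] There is $\eps_0\in(0,1/2)$ such that, along a geodesic with $\rho(0)\leq\eps_0$ and $\dot\rho(0)\leq0$, the function $\rho$ decreases and $\rho(t)\leq C\rho(0)e^{-t}$ for $t\geq0$. Hence for $\eps\leq\eps_0$ a geodesic meets $M_\eps$ in a single interval, of length $\ell_\eps\leq\ell_{\eps_0}+2|\log\eps|+C$.
\item[(G2)] Escaping geodesics meet $\partial M$ orthogonally. Each $(y,\eta)$ is the incoming datum of exactly one geodesic $\gamma$. If time is normalized by $e^{-t}\rho\to1$ as $t\to-\infty$, then $\dot\gamma(t)$ is smooth in $(y,\eta,t)$ and the Liouville measure is $d\gamma\,dt$, where $d\gamma:=dy\,d\eta$. The same holds for outgoing data. The map $S$ is a diffeomorphism between open sets, and the first variation formula reads
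\begin{equation}\label{eq:dL}
dL=\eta_+dy_+-\eta_-dy_-.
\end{equation}
\item[(G3)] As $\eta_-\to\pm\infty$, the geodesic has diameter $\OO(1/|\eta_-|)$ for $\rho^2g$, the point $y_+$ tends to $y_-$ from the side given by the sign of $\eta_-$, and $L=2\log(2/|\eta_-|_h)+o(1)$.
\item[(G4)] The function $L(y_-,\eta_-)$, for large $|\eta_-|$, determines the Taylor series of $h_\rho$ at $\rho=0$ (\cite[Theorem 1.3]{GGSU} and its proof).
\end{itemize}

If the trapped set is hyperbolic, the vectors trapped in the past or in the future have measure zero, and the measure of those staying in $M_{\eps_0}$ for a time $T$ decays exponentially \cite[Proposition 2.4]{Gu}. By Santal\'o's formula and (G1),
\begin{equation}\label{eq:escape}
\int_{\{\ell_\eps>T\}}d\gamma\leq\eps^{-C}e^{-cT},\qquad T\geq0.
\end{equation}

\subsection{The renormalized distance}

In this paragraph all geodesics are taken in $\wt M$.

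\begin{lemm}\label{lem:D}
Let $g$ be asymptotically hyperbolic and let $x\neq y$ be in $\partial\wt M$.
\begin{enumerate}
\item There is a minimizing geodesic from $x$ to $y$, and any such geodesic has $L=D(x,y)$. Any curve from $x$ to $y$ meeting the boundary orthogonally has $L\geq D(x,y)$. The minimizing geodesics with endpoints in a small compact neighborhood of $(x,y)$ form a compact family.
\item If $(x,\eta)$ is the incoming datum of such a geodesic then, uniformly on this family,
\[
D(x',y)\leq D(x,y)-\eta\,(x'-x)+\OO(|x'-x|^2).
\]
\item Assume that $g$ has no conjugate points. Then no geodesic has equal endpoints, distinct geodesics with a common endpoint are disjoint, and $\{\eta: y_+(x,\eta)=y\}$ is an interval.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The curves $t\mapsto x_{e^{-t}}$ have unit speed, so $d(x_\eps,y_\eps)+2\log\eps$ decreases as $\eps\downarrow0$. Thus the minimizing segments from $x_\eps$ to $y_\eps$ spend a bounded time in $\wt M_{\eps_0}$. Their incoming data are bounded, by (G3). A subsequence therefore converges to a minimizing geodesic from $x$ to $y$. These bounds are locally uniform in $(x,y)$, which gives compactness. A curve orthogonal to the boundary at $x$ crosses $\{\rho=\eps\}$ at distance $o(1)$ from $x_\eps$, and the assertions on $L$ follow.

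(2) Near $x$ the geodesic is a graph $\rho\mapsto y(\rho)$ with $y'=\OO(\rho)$. Add $(x'-x)\chi(\rho)$ to this function, where $\chi$ is a cutoff equal to $1$ near $0$. The renormalized length of the new curve is smooth in $x'$, with derivative $-\eta$ at $x$. Now apply (1).

(3) All geodesics minimize, and the distance between two geodesic rays with the same endpoint tends to zero. So no geodesic has equal endpoints. If two such rays met, cutting the corner would contradict minimality. Finally, a geodesic issued from $x$ between two geodesics from $x$ to $y$ stays between them, so it ends at $y$.
\end{proof}

A \textit{marking} between two surfaces is a diffeomorphism $\beta:\partial\wt M_1\to\partial\wt M_2$ which conjugates $\Gamma_1$ to $\Gamma_2$ and preserves the boundary orientation, for suitable orientations of $\wt M_1$ and $\wt M_2$. When $M_1=M_2$, the identity is a marking.

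\begin{lemm}\label{lem:DS}
Identify the boundaries by a marking. Assume that $D_1=D_2$ and that $g_1$ has no conjugate points.
\begin{enumerate}
\item If a minimizing $g_2$-geodesic with incoming datum $(x,\eta)$ ends at $y$, so does the $g_1$-geodesic with this datum.
\item If $g_2$ has no conjugate points either, then $S_1=S_2$ and $L_1=L_2$ on the universal covers.
\end{enumerate}
\end{lemm}

\begin{proof}
For $x'$ near $x$, let $(x',\eta')$ be the incoming datum of a $g_1$-geodesic from $x'$ to $y$. Adding the inequalities of Lemma \ref{lem:D}(2) for the two metrics gives $(\eta'-\eta)(x'-x)\geq-C|x'-x|^2$. Let $x'$ tend to $x$ from each side. By compactness, the interval $\{\eta'':y^1_+(x,\eta'')=y\}$ contains a point $\geq\eta$ and a point $\leq\eta$. This proves (1).

In case (2), the maps $y^1_+,y^2_+$ therefore have the same domain and the same values, and $L_1=D(y_-,y_+)=L_2$. Since $S$ is a diffeomorphism, $dy_+\neq0$, so \eqref{eq:dL} determines $\eta_+$.
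\end{proof}

\subsection{Jacobi fields}

We identify normal Jacobi fields with solutions of $\ddot j+Kj=0$, and denote by $J$ the solution with $J(0)=0$, $\dot J(0)=1$. If there are no conjugate points and $|K|\leq k^2$, then $|\dot J/J|\leq k\coth(kt)$ for $t>0$, and each geodesic carries a positive solution $j$ with $|\dot j/j|\leq k$ (see \cite{Eb}). For $\psi\in H^1_0$ on a geodesic segment, the index form is then
\begin{equation}\label{eq:index}
\II(\psi):=\int(\dot\psi^2-K\psi^2)\,dt=\int\big(\dot\psi-(\dot j/j)\psi\big)^2dt.
\end{equation}

\begin{lemm}\label{lem:coer}
Assume that $g$ has no conjugate points.
\begin{enumerate}
\item If the trapped set is hyperbolic, then $\II(\psi)\geq\eps^C\|\psi\|_{H^1}^2$ on all segments in $M_\eps$.
\item If $g$ is Anosov, then $\II(\psi)\geq c\|\psi\|^2_{H^1}$ on all segments.
\end{enumerate}
\end{lemm}

\begin{proof}
As $K$ is bounded, it is enough to control $\|\psi\|_{L^2}$. Suppose that the first Dirichlet eigenvalue of $-\partial_t^2-K$ tends to $0$ along a sequence of segments. Normalize the eigenfunctions by $0\leq\psi_n\leq\psi_n(0)=1$. At the maximum, $K\geq-o(1)$, so the corresponding points stay in a compact set. In the limit we get a Jacobi field $0\leq\psi\leq1=\psi(0)$ on an interval $(a,b)$, vanishing at the finite endpoints.

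If $a$ is finite, then $b=+\infty$ because there are no conjugate points. The positive function $j/\psi$ has derivative $-c\psi^{-2}\leq-c$ with $c>0$, which is absurd. Likewise $b$ is infinite. So $\psi$ is a bounded Jacobi field on a complete geodesic, and (2) follows. If the segments lie in $M_{\eps_0}$, this geodesic is trapped, which contradicts hyperbolicity. So (1) holds for $\eps=\eps_0$.

Now take a segment in $M_\eps$. Let $\chi(t)$ be the minimum of $1$ and of the distance from $t$ to the complement of the interval spent in $M_{\eps_0}$. By (G1), the set $\{\chi<1\}$ lies within time $C|\log\eps|$ of the endpoints. On this set, \eqref{eq:index} and Gronwall's lemma give $|\psi|\leq\eps^{-C}\II(\psi)^{1/2}$. Moreover $\II(\chi\psi)^{1/2}\leq\II(\psi)^{1/2}+\|\dot\chi\psi\|_{L^2}$, and the case $\eps=\eps_0$ applies to $\chi\psi$.
\end{proof}

\section{Holomorphic first integrals}\label{sec:hol}

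In this section $M$ is oriented, and $g$ has no conjugate points and a hyperbolic trapped set. We write $A\preceq B$ for $A\leq\eps^{-C}B$, with $C$ independent of $\eps\leq\eps_0$. All norms are defined by $g$. We fix cutoffs $\chi_k$, $k\geq0$, which are non-decreasing functions of $\rho$ with uniformly bounded $g$-derivatives, equal to $1$ on $M_{e^{-k}\eps}$ and supported in $M_{e^{-k-1}\eps}$.

Let $R_\theta$ be the rotation in the fibers of $SM$. A function $w$ on $SM$ has Fourier modes $w_m$, satisfying $w_m\circ R_\theta=e^{im\theta}w_m$. We denote by $\Omega_m$ the space of smooth functions of mode $m$. Thus $\Omega_0$ consists of the functions on $M$, and $\Omega_1$ of the $(1,0)$-forms. For compactly supported $\phi$ we set
\[
I\phi(\gamma):=\int_\R\phi(\dot\gamma(t))\,dt,\qquad \Pi\phi:=\int_\R\phi\circ\varphi_t\,dt,\qquad \Pi_m\phi:=(\Pi\phi)_m .
\]
These are defined almost everywhere. For $\phi,\phi'\in\Omega_m$ we have $\langle\Pi_m\phi,\phi'\rangle=\langle I\phi,I\phi'\rangle_{L^2(d\gamma)}$.

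\subsection{Dependence on the endpoints}

For $p\neq q\in\wt M$, put $d=d(p,q)$. Let $v_p,v_q$ be the unit tangents at the ends of the geodesic segment from $p$ to $q$, let $P:=1/J(d)$, and let $\tau(p,q)$ be the integral of $\phi\in C^\infty(SM)$ along this segment. Set $\Lambda:=(1+d)/\eps$. In polar coordinates one sees that $P\,dp\,dq=d\gamma\,dt_p\,dt_q$, where $t_p<t_q$ are the times of $p,q$ on $\gamma$. So \eqref{eq:escape} gives, for every $N$,
\begin{equation}\label{eq:int}
\int_{(\wt M_\eps\times\wt M_\eps)/\Gamma}\Lambda^NP\,dp\,dq\preceq1.
\end{equation}

\begin{lemm}\label{lem:two}
Fix $r_0>0$. For $p,q\in\wt M_\eps$ with $d\geq r_0$, the derivatives of order $k\geq1$ of $d$, $v_p$, $v_q$ and $\log P$ are bounded by $\Lambda^{C_k}$. Moreover,
\[
|\tau|+|d\tau|\leq\Lambda^C\|\phi\|_{C^2},\qquad|d_pd_q\tau|\leq\Lambda^CP\,\|\phi\|_{C^2}.
\]
\end{lemm}

\begin{proof}
By Lemma \ref{lem:coer}, the Dirichlet Green function $G$ of $-\partial_t^2-K$ on the segment satisfies $0\leq G\preceq1$. Hence the Dirichlet problem for the Jacobi operator has a solution whose $C^1$ norm is at most $\Lambda^C$ times the sup norm of the data. (For the tangential component the operator is just $\partial_t^2$.)

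Parametrize nearby segments $c$ on the fixed interval $[0,d]$, and differentiate the geodesic equation with respect to the endpoints. Each covariant derivative $Y$ of $c$ solves such a Dirichlet problem. Its boundary values are bounded, and its source is a polynomial with bounded coefficients in the lower order derivatives and their first $t$-derivatives. By induction, $|Y|+|\dot Y|\leq\Lambda^{C_k}$. This bounds $d\tau$ and the derivatives of $d$, $v_p$, $v_q$ and $Q:=K(c)|\dot c|^2$. For the equation $\ddot J+QJ=0$ on $[0,d]$, one has the variation formulas
\[
\delta\log J(d)=-\int_0^dG(t,t)\,\delta Q(t)\,dt,\qquad\delta G=G\,\delta Q\,G.
\]
Iterating them bounds the derivatives of $\log P$.

It remains to estimate $d_pd_q\tau$. We have $d_q\tau(v_q)=\phi(v_q)$ and $|\nabla_pv_q|=P$. Differentiating in $p$ gives the bound for the components of $d_pd_q\tau$ along $v_q$. The components along $v_p$ are treated in the same way.

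Now move both $p$ and $q$ normally. The variation fields are the Jacobi fields $j^*$ and $j$ with boundary values $(1,0)$ and $(0,1)$, and $j(s)j^*(s')=P\,G(s,s')$ for $s\leq s'$. Given $t$, choose an interval of length $r_0$ in $[0,d]$ containing $t$. Then $(|j|+|\dot j|)(t)$ is controlled by the maximum of $j$ on its left half, and $(|j^*|+|\dot j^*|)(t)$ by the maximum of $j^*$ on its right half. Hence
\[
(|j|+|\dot j|)(|j^*|+|\dot j^*|)\preceq P\quad\text{on }[0,d].
\]
The mixed derivative of $c$ vanishes at both ends and has a source bilinear in $(j,\dot j)$ and $(j^*,\dot j^*)$. It is therefore $\OO(\Lambda^CP)$ in $C^1$. The mixed derivative of $\tau$ is the integral of a linear expression in this field and its $t$-derivative, plus another such bilinear expression. This concludes the proof.
\end{proof}

\subsection{A stability estimate}

\begin{lemm}\label{lem:stab}
If $m\in\{0,1\}$ and $\phi\in\Omega_m$ is supported in $M_\eps$, then
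\[
\|\phi\|_{L^2}\preceq\|I\phi\|_{L^2}^{1/4}\,\|\phi\|_{C^2}^{3/4}.
\]
\end{lemm}

\begin{proof}
We first take for $\phi$ a real function or a real $1$-form supported in $M_\eps$, and compute in two ways
\[
\mathcal J:=\int_{(\wt M\times\wt M)/\Gamma}\chi_0(q)\,d\chi_2(p)\wedge d_q\tau\wedge d_pd_q\tau .
\]
On the support of the integrand $d\geq1$. The integral converges absolutely, by Lemma \ref{lem:two} and \eqref{eq:int}. To apply Stokes' formula on $\wt M$, we insert a cutoff $\vartheta(d/T)$, with $\vartheta$ compactly supported and equal to $1$ near $0$. In both applications below, the term containing the derivative of the cutoff is bounded by a multiple of the integral of $\Lambda^CP$ over $\{d\geq cT\}$. It tends to $0$ as $T\to\infty$, by \eqref{eq:int}.

Stokes' formula in $q$ gives $\mathcal J=\pm\int\tau\,d\chi_0(q)\wedge d\chi_2(p)\wedge d_pd_q\tau$. Here $p$ and $q$ lie outside the interior of $\wt M_\eps$, so by (G1), $\tau$ equals $0$ or $I\phi(\gamma)$. Lemma \ref{lem:two}, the Cauchy--Schwarz inequality and \eqref{eq:escape} yield
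\begin{equation}\label{eq:J1}
|\mathcal J|\preceq\|I\phi\|_{L^2}\|\phi\|_{C^2}.
\end{equation}

For the second computation, fix $q$. Let $\theta(p)$ be the angle of $v=v_q$, let $n=R_{\pi/2}v$, and write $d_q\tau=\phi(v)\,v^\flat+u\,n^\flat$. Up to a universal sign, $d_q\tau\wedge d_pd_q\tau$ is the product of the area form in $q$ with the $1$-form in $p$
\[
(\phi^2+u^2)\,d_p\theta+\phi\,d_pu-u\,d_p\phi .
\]
If $\phi$ is a function, set $\wt u=u$; this $1$-form is $(\phi^2+\wt u^2)\,d_p\theta+d_p(\phi\wt u)$. If $\phi$ is a $1$-form, set $\wt u=u-\phi(n)$; since $d_p\phi(v)=\phi(n)\,d_p\theta$ and $d_p\phi(n)=-\phi(v)\,d_p\theta$, it is $\wt u^2d_p\theta+d_p(\phi\wt u)$.

The exact term does not contribute to $\mathcal J$. Indeed, $d_p(\phi\wt u)$ is $\OO(\Lambda^CP)$ for $d\geq1$ and has integral zero on small circles around $q$, so Stokes' formula in $p$ applies. Consequently
\begin{equation}\label{eq:J2}
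|\mathcal J|=\int\chi_0(q)\,E\;d\nu_\gamma(t_p)\,dt_q\,d\gamma,
\end{equation}
where $E=\phi^2+\wt u^2$ for a function and $E=\wt u^2$ for a $1$-form. Here $d\nu_\gamma$ is the differential of $\chi_2\circ\gamma$ on the incoming part of $\gamma$; by (G1), it is a probability measure.

For a function, \eqref{eq:J1} and \eqref{eq:J2} give $\|\phi\|^2_{L^2}\preceq\|I\phi\|_{L^2}\|\phi\|_{C^2}$. This proves the case $m=0$, since $\|\phi\|_{L^2}\preceq\|\phi\|_{C^2}$.

For a $1$-form, write $d\phi=F\,d\mathrm{vol}$. The first variation formula gives $\wt u=-J(d)^{-1}\int_0^dJF\,dt$, so that
\[
\big(\partial_{t_q}+\dot J(d)/J(d)\big)\wt u=-F(q).
\]
The coefficient $\dot J/J$ is bounded for $d\geq1$. Multiply by $F(q)$, integrate by parts in $t_q$, and integrate against $d\nu_\gamma\,d\gamma$. We get $\|F\|_{L^2}^2\leq C|\mathcal J|^{1/2}\|F\|_{H^1}$, whence
\[
\|d\phi\|_{L^2}\preceq\|I\phi\|_{L^2}^{1/4}\|\phi\|_{C^2}^{3/4}.
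\]
This extends to complex $1$-forms. If $\phi\in\Omega_1$, write $\phi=a\,\omega_0$, where $\omega_0$ is a fixed nowhere vanishing holomorphic $1$-form on the bordered Riemann surface $\ov M$. Then $d\phi=\ov\partial a\wedge\omega_0$, and $2\|\ov\partial a\|^2_{L^2}=\|da\|^2_{L^2}$ because $a$ has compact support. The Poincar\'e inequality for $\rho^2g$ now gives $\|\phi\|_{L^2}\preceq\|d\phi\|_{L^2}$.
\end{proof}

\subsection{Construction of the first integrals}

\begin{lemm}\label{lem:surj}
Let $m\in\{0,1\}$, and let $f\in\Omega_m$ be a fixed function or $(1,0)$-form, smooth on $\ov M$. There is a $C^2$ function $\psi$ of mode $m$, supported in $M_{e^{-3}\eps}$, such that $\Pi_m\psi=f$ on $M_\eps$ and $\|\psi\|_{C^2}\preceq1$.
\end{lemm}

\begin{proof}
In polar coordinates,
\[
\Pi_m\phi(p,v)=\frac1\pi\int_{\wt M}\phi(q,\mathcal P_{p,q}v)\,P(p,q)\,dq,
\]
where $\mathcal P_{p,q}$ is parallel transport. Using a cutoff in $d$ supported below the injectivity radius, split $\Pi_m=\Pi'+\Pi''$. In normal coordinates at $p$, the kernel of $\Pi'$ is $(\pi|q|)^{-1}$ times this cutoff. So $\Pi'$ is a uniformly elliptic pseudodifferential operator of order $-1$ on a manifold of bounded geometry. By the uniform calculus \cite{Ko,Sh}, there is an operator $B$, bounded $H^{s+1}\to H^s$ for all $s$ and with kernel supported in $\{d\leq1\}$, such that $B\Pi'-1$ is bounded $H^{-k}\to H^k$ for all $k$.

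By Lemma \ref{lem:two} and \eqref{eq:int}, every derivative of the kernel of $\Pi''$ has norm $\preceq1$ in $L^1(M_\eps\times M_\eps)$. This holds for all $\eps$, so by Sobolev embedding the same is true in $L^\infty$. Therefore $B\Pi_m=1-R$, where $\chi_0R\chi_0:H^{-k}\to H^k$ has norm $\preceq1$. Likewise $\chi_2\Pi_m\chi_2:H^s\to H^{s+1}$ has norm $\preceq1$.

Let $\phi\in\Omega_m$ be supported in $M_\eps$, and put $a=\|\chi_2\Pi_m\phi\|_{H^{-4}}$ and $b=\|\phi\|_{H^{-5}}$. We have $\phi=\phi'+\phi''$, with $\phi'=\chi_0B\chi_2\Pi_m\phi$ and $\phi''=\chi_0R\phi$. Thus $\|\phi'\|_{H^{-5}}\leq Ca$ and $\|\phi''\|_{H^k}\preceq b$ for each $k$. It follows that
\[
\|I\phi''\|_{L^2}^2=\langle\chi_2\Pi_m\phi,\phi''\rangle-\langle\phi',\chi_2\Pi_m\phi''\rangle\preceq ab.
\]
Lemma \ref{lem:stab}, applied to $\phi''$ with $\eps/e$ in place of $\eps$, gives $b\preceq a+a^{1/8}b^{7/8}$. Hence $b\preceq a$, and
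\[
|\langle\phi,f\rangle|\leq b\,\|\chi_0f\|_{H^5}\preceq\|\chi_2\Pi_m\phi\|_{H^{-4}}.
\]
By the Hahn--Banach theorem there is $\psi_0\in H^4\subset C^2$, of mode $m$ and norm $\preceq1$, such that $\langle\phi,f\rangle=\langle\chi_2\Pi_m\phi,\psi_0\rangle$ for all such $\phi$. Take $\psi=\chi_2\psi_0$.
\end{proof}

\begin{prop}\label{prop:W}
Let $f$ be a holomorphic function ($m=0$) or a holomorphic $1$-form ($m=1$), smooth on $\ov M$. There is $W\in L^2(SM_\eps)$, constant along almost every geodesic, such that $W_m=f$, $W_k=0$ for $k<m$, and $\|W\|_{L^2}\preceq1$. For every $T\geq1$ one can write $W=W^\flat+W^\sharp$ with
\[
\|W^\flat\|_{C^1}\preceq e^{CT},\qquad\|W^\sharp\|_{L^2}\preceq e^{-cT},
\]
the constants being independent of $T$.
\end{prop}

\begin{proof}
Let $w=\Pi\psi$, with $\psi$ as in Lemma \ref{lem:surj}. Then $Xw=0$, and $\|w\|_{L^2(SM_\eps)}\preceq1$ by \eqref{eq:escape}. Reversing geodesics shows that $w$ has only modes of the parity of $m$. Set $W=\sum_{k\geq m}w_k$.

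Recall that $X=X_++X_-$, where $X_\pm:\Omega_k\to\Omega_{k\pm1}$, and that the kernel of $X_-$ on $\Omega_0$ and $\Omega_1$ consists of the holomorphic functions and forms \cite{GK}. The modes of $XW$ of order $k>m$ are those of $Xw$, so they vanish. The only other mode is $X_-w_m=X_-f=0$. Hence $XW=0$ over $M_\eps$.

Define $W^\flat$ in the same way, starting from $w^\flat=\int_{-T}^T\psi\circ\varphi_t\,dt$. By bounded geometry, $\|w^\flat\|_{C^2}\preceq e^{CT}$. By \eqref{eq:escape}, $\|w-w^\flat\|_{L^2(SM_\eps)}\preceq e^{-cT}$. To conclude, note that the projection onto the modes $k\geq m$ is bounded on $L^2$ and from $C^2$ to $C^1$.
\end{proof}

\section{Construction of the conformal map}\label{sec:conf}

\begin{prop}\label{prop:conf}
Let $(M_1,g_1)$, $(M_2,g_2)$ be oriented asymptotically hyperbolic surfaces with no conjugate points, hyperbolic trapped sets and the same oriented boundary. Assume that $S_1=S_2$ and $h^1_\rho-h^2_\rho=\OO(\rho^\infty)$. Then there is a smooth conformal diffeomorphism $\Phi:\ov M_1\to\ov M_2$ which, in the coordinates \eqref{eq:normal}, equals $\mathrm{Id}+\OO(\rho^\infty)$.
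\end{prop}

The main step is the following identity.

\begin{lemm}\label{lem:flux}
Let $f$ be a holomorphic function on $\ov M_1$ and $\omega$ a holomorphic $1$-form on $\ov M_2$, both smooth up to the boundary. Then $\int_{\partial M}f\omega=0$.
\end{lemm}

\begin{proof}
Identify the two collars, and write $h^i_\rho=a_i^2dy^2$ with $(\rho,y)$ positively oriented. We identify the unit tangent bundles over the collar by means of the coordinates $(\rho,y,\theta)$ of the vector
\[
\cos\theta\,\rho\partial_\rho+\sin\theta\,\rho a_i^{-1}\partial_y .
\]
Then $X_1-X_2=\OO(\rho^\infty)$. Let $\Sigma_-$ and $\Sigma_+$ be the sets of vectors over $\{\eps/e\leq\rho\leq\eps\}$ with $\cos\theta\geq0$ and $\cos\theta\leq0$ respectively. On $\Sigma_\pm$, define
\[
\Psi_\pm:=\lim_{t\to\pm\infty}\varphi^2_{-t}\circ\varphi^1_t .
\]
By (G1), the $t$-derivative of $\varphi^2_{-t}\varphi^1_t(v)$ is at most $C_Ne^{C|t|}(\eps e^{-|t|})^N$ for every $N$. So the limit exists and moves points by $\OO(\eps^\infty)$. The same estimate shows that $\Psi_\pm$ sends a vector of a $g_1$-geodesic to the vector of the $g_2$-geodesic with the same outgoing (resp. incoming) datum, at the same normalized time. By (G2), it is injective and preserves the Liouville measure.

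Let $W^1$ and $W^2$ be given by Proposition \ref{prop:W} for $(g_1,f)$ and $(g_2,\omega)$, with $e^{-2}\eps$ in place of $\eps$. Set $\wt W=W^2\circ\Psi_\pm$ on $\Sigma_\pm$. Since $S_1=S_2$, the maps $\Psi_-$ and $\Psi_+$ send the two ends of a $g_1$-geodesic into the same $g_2$-geodesic. So $W^1\wt W$ takes a single value along almost every $g_1$-geodesic. The integral of $X_1\chi_0$ along a non-trapped geodesic is zero. Therefore, with $\mu_1$ the Liouville measure,
\begin{equation}\label{eq:flux}
\int_{\Sigma_-\cup\Sigma_+}(X_1\chi_0)\,W^1\wt W\,d\mu_1=0.
\end{equation}

The decomposition of $W^2$ gives $\|\wt W-W^2\|_{L^2(\Sigma_\pm)}\preceq e^{CT}\OO(\eps^\infty)+e^{-cT}$. Taking $T=N|\log\eps|$ with $N$ arbitrary, we see that this norm is $\OO(\eps^\infty)$. As $\|W^1\|_{L^2}\preceq1$, we may replace $\wt W$ by $W^2$ in \eqref{eq:flux}, at the cost of an error $\OO(\eps^\infty)$.

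The product $W^1W^2$ has only modes $k\geq1$, and its mode $1$ is $-ie^{i\theta}\rho a_2^{-1}f\,\omega(\partial_y)$. Moreover $X_1\chi_0=\rho\chi_0'(\rho)\cos\theta$ and $d\mu_1=a_1\rho^{-2}d\rho\,dy\,d\theta$. Integrating in $\theta$, we find
\[
\int\chi_0'(\rho)\,\frac{a_1}{a_2}\,f\,\omega(\partial_y)\,dy\,d\rho=\OO(\eps^\infty).
\]
The lemma follows by letting $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
Let $\mathcal A_i$ be the algebra of holomorphic functions on $M_i$ that are smooth on $\ov M_i$. Given $f\in\mathcal A_1$, let $u$ be the harmonic function on $\ov M_2$ with the same boundary values. The form $\omega=\partial\ov u$ is holomorphic, so
\[
0=\int_{\partial M}u\,\omega=\int_{M_2}\ov\partial u\wedge\partial\ov u,
\]
and $u\in\mathcal A_2$. By symmetry, $\mathcal A_1$ and $\mathcal A_2$ have the same boundary values. By the maximum principle, this identifies them isometrically.

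We conclude as in \cite{Be}. The uniform closure of $\mathcal A_i$ is the algebra of holomorphic functions continuous on $\ov M_i$, and its characters are the evaluations at points of $\ov M_i$ \cite{Ar}. So there is a homeomorphism $\Phi$, equal to the identity on the boundary, with $f_2\circ\Phi=f_1$ for corresponding functions. Near each point of $\ov M_2$, some $f_2\in\mathcal A_2$ is a smooth embedding into $\mathbb C$. Hence $\Phi$ is holomorphic and smooth up to the boundary, and so is $\Phi^{-1}$ by symmetry.

Finally, the Cauchy--Riemann equations determine the Taylor series of $\Phi$ at $\rho=0$ from its boundary values. The identity of the collar solves these equations up to $\OO(\rho^\infty)$, so it has the same Taylor series.
\end{proof}

\section{Recovering the marking}\label{sec:mark}

In this section the metrics are Anosov. Our goal is the following statement.

\begin{prop}\label{prop:mark}
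Under the assumptions of Theorem \ref{th:scat}, there is a marking $\beta$, lifting the identity of $\partial M$, such that $D_2(\beta(x),\beta(y))=D_1(x,y)$.
\end{prop}

\subsection{The circle at infinity}

For closed surfaces the next lemma is classical \cite{HP}.

\begin{lemm}\label{lem:stable}
Along the geodesic of $v\in SM$ there is a unique Jacobi field $j$ with $j(0)=1$ that is bounded for $t\geq0$. It satisfies $0<j(t)\leq Ce^{-ct}$ for $t\geq0$. The function $r(v):=-\dot j(0)$ is bounded and $C^1$ on $SM$, with bounded differential.
\end{lemm}

\begin{proof}
For $T\geq2$, let $j_T=J\int_t^TJ^{-2}$ be the solution with $j_T(0)=1$ and $j_T(T)=0$. The function $r_T:=-\dot j_T(0)$ is smooth and uniformly bounded on $SM$. The product $Jj_T$ is the Green function of $[0,T]$ on the diagonal, so $Jj_T\leq C$ by Lemma \ref{lem:coer}(2). Thus $z:=j_T/J$ satisfies $\dot z=-J^{-2}\leq-z/C$, and $z(1)\leq C$. Hence $z$ and $j_T^2=(Jj_T)z$ decay exponentially, uniformly in $v$ and $T$. It follows that $j_T$ increases, locally uniformly in $(v,t)$, to a solution $j\leq Ce^{-ct}$. It is the only bounded one, since $\int^\infty J^{-2}<\infty$ forces $J$ to be unbounded.

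Let $\zeta$ be a unit vector in $T_v(SM)$ and $Y$ the corresponding Jacobi field. Its tangential part is constant, and its normal part is a combination of $j$ and $J$ with bounded coefficients. So $|Y|\leq C(1+J)$. We have
\[
dr_T(\zeta)=-\int_0^Tj_T^2\,dK(Y)\,dt,
\]
and the integrand is at most $Cj_T\leq Ce^{-ct}$. Therefore $dr_T$ is bounded and converges locally uniformly.
\end{proof}

We call $j$ the \textit{stable} field. Reversing time gives the unstable field, which is independent of $j$ because no Jacobi field is bounded on $\R$. In particular, the trapped set is hyperbolic.

The vector $X$ and the stable direction span a $C^1$ plane field on $S\wt M$. It is flow-invariant, hence integrable, and it is transverse to the fibers. Since $\wt M$ is simply connected, its leaves are the graphs of unit vector fields $v_\xi$ on $\wt M$. The leaf space $\Sc$ is a $C^1$ circle, on which $\Gamma$ acts. The map $(z,\xi)\mapsto v_\xi(z)$ is $C^1$, and $\xi\mapsto v_\xi(z)$ is a diffeomorphism for each $z$. With $n_\xi=R_{\pi/2}v_\xi$, we have
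\begin{equation}\label{eq:vxi}
\nabla_Yv_\xi=-r(v_\xi)\,\langle Y,n_\xi\rangle\,n_\xi .
\end{equation}

Geodesics in the same leaf stay at bounded distance in the future. So the escaping vectors form an open union of leaves, which is dense as its complement has measure zero. On this set the endpoint $y_+$ is a submersion by (G2). Its differential vanishes on the plane field, since a variation fixing $y_+$ has a normal Jacobi field that decays in the future. Hence $y_+$ induces a local diffeomorphism from a dense open subset of $\Sc$ to $\partial\wt M$. It is injective by Lemma \ref{lem:D}(3). It is onto, because limits of minimizing segments join any point of $\wt M$ to any boundary point.

From now on we regard $\partial\wt M$ as a dense open subset of $\Sc$. An orientation of $\wt M$ orients $\Sc$, compatibly with the boundary orientation of $\partial\wt M$. We denote by $\pi:\partial\wt M\to\partial M$ the projection.

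\subsection{Symmetries of the circle at infinity}

Choose one point in each component of $\partial M$. Let $Z\subset\Sc$ be the union of their preimages and of $\Sc\setminus\partial\wt M$. This set is closed, $\Gamma$-invariant and nowhere dense. We call \textit{gaps} the components of $\Sc\setminus Z$. The endpoints of a gap lie in $\partial\wt M$, and $\pi$ is injective on each gap. We measure arcs of $\Sc$ by their angle at a fixed point $o\in\wt M$.

\begin{lemm}\label{lem:porous}
There is $c_0>0$ such that every arc $A\subset\Sc$ contains an arc of length $c_0|A|$ disjoint from $Z$.
\end{lemm}

\begin{proof}
Fix a small $\theta_0>0$. We claim that there is $c>0$ such that, for every $z\in\wt M$, an arc seen from $z$ under an angle $\geq\theta_0$ contains an arc disjoint from $Z$ seen under an angle $c$. If $\rho(z)$ is small enough, the directions making an angle $\geq\theta_0/4$ with $\nabla\rho$ end in a short interval of $\partial\wt M$, by (G1) and (G3). This interval contains at most one point of $Z$, and the claim follows. The remaining points $z$ form a compact set modulo $\Gamma$, and for them the claim holds because $Z$ is closed and nowhere dense.

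It remains to treat $A=[0,\xi_1]$ with $\xi_1<\theta_0$. Let $\gamma$ be the geodesic from $o$ tangent to $v_0$, and let $\theta(t,\xi)$ be the angle at $\gamma(t)$ from $\dot\gamma$ to $v_\xi$. By \eqref{eq:vxi}, $\partial_t\theta=r(v_\xi)\sin\theta$. Since $r$ and its differential are bounded,
\[
\partial_t\log\theta=r(\dot\gamma)+\OO(\theta),\qquad\partial_t\log\partial_\xi\theta=r(\dot\gamma)+\OO(\theta).
\]
By Lemma \ref{lem:stable}, $\int_s^tr(\dot\gamma)\geq c(t-s)-C$ for $s\leq t$. If $\theta_0$ is small, the first equation shows that $\theta(t,\xi_1)$ first reaches $\theta_0$ at a finite time $T$, and that $\int_0^T\theta(t,\xi_1)\,dt\leq C$. By the second equation, $\partial_\xi\theta(T,\cdot)$ varies by a bounded factor on $A$. We conclude by applying the claim at $z=\gamma(T)$.
\end{proof}

The next argument is a variant of \cite[Lemma 5]{FN}.

\begin{lemm}\label{lem:rigid}
Let $\sigma$ be a $C^1$ diffeomorphism of $\Sc$ such that $\sigma(\partial\wt M)=\partial\wt M$ and $\pi\circ\sigma=\pi$. If $\sigma$ has a fixed point in $\partial\wt M$, then $\sigma=\mathrm{Id}$.
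\end{lemm}

\begin{proof}
The map $\sigma$ permutes the gaps, and it is the identity on any gap that it preserves. It is also the identity near any fixed point in $\partial\wt M$. Suppose $\sigma\neq\mathrm{Id}$, and let $0$ be the right endpoint of a maximal arc on which $\sigma=\mathrm{Id}$. Then $\sigma'(0)=1$ and $0\notin\partial\wt M$. In particular $0$ is not an endpoint of a gap. So we can choose $\delta\in Z$, $\delta>0$, such that $|\sigma'-1|\leq\kappa$ on $[0,\delta]$, where $\kappa(1+2/c_0)<1/2$.

Suppose that some gap in $[0,\delta]$ is not preserved, and let $A=(a,b)$ be a longest one. We claim that $\sigma$ has a fixed point in $[0,a]$ within distance $2|A|/c_0$ of $a$. If $a\leq2|A|/c_0$, the point $0$ will do. Otherwise, by Lemma \ref{lem:porous}, the arc $[a-2|A|/c_0,a]$ meets a gap longer than $A$. That gap lies in $[0,a]$, so it is preserved, hence fixed pointwise. This proves the claim.

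The midpoint of $A$ is thus moved by at most $\kappa(1+2/c_0)|A|<|A|/2$. So $\sigma(A)$ meets $A$, and $\sigma(A)=A$, a contradiction. All the gaps in $[0,\delta]$ are therefore fixed pointwise. By density $\sigma=\mathrm{Id}$ on $[0,\delta]$, contrary to the choice of $0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mark}}

For $x\in\partial\wt M$, let $E_x(\eta)\in\Sc$ be the leaf containing the geodesic with incoming datum $(x,\eta)$. The map $E_x$ is $C^1$. The normal Jacobi field obtained by varying $\eta$ is non-zero and bounded in the past, so it is not stable. Hence $E_x'\neq0$. Moreover $E_x$ omits $x$, by Lemma \ref{lem:D}(3), and tends to $x$ from opposite sides as $\eta\to\pm\infty$, by (G3). So $E_x:\R\to\Sc\setminus\{x\}$ is a $C^1$ diffeomorphism.

Let $x_i\in\partial\wt M_i$, $i=1,2$, lie over the same point of $\partial M$, and set
\[
\beta_{x_1,x_2}:=E^2_{x_2}\circ(E^1_{x_1})^{-1},\qquad\beta_{x_1,x_2}(x_1):=x_2 .
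\]
This is a homeomorphism $\Sc_1\to\Sc_2$, and a $C^1$ diffeomorphism away from $x_1$. Since $S_1=S_2$, it maps $\partial\wt M_1$ onto $\partial\wt M_2$ and lifts the identity of $\partial M$. In particular it is a local diffeomorphism near $x_1$ as well.

Fix one of these maps and call it $\beta$. For any $x\in\partial\wt M_1$, Lemma \ref{lem:rigid} applies to $\beta^{-1}\circ\beta_{x,\beta(x)}$, so $\beta_{x,\beta(x)}=\beta$. This means that $\beta$ intertwines the scattering maps of the universal covers. Next, let $\gamma_1\in\Gamma_1$. There is $\gamma_2\in\Gamma_2$ such that $\gamma_2^{-1}\beta\gamma_1\beta^{-1}$ has a fixed point in $\partial\wt M_2$, and by the same lemma $\beta\gamma_1\beta^{-1}=\gamma_2$. Exchanging the two surfaces, we see that $\beta$ conjugates $\Gamma_1$ to $\Gamma_2$. Being a homeomorphism of circles, it preserves suitably chosen orientations. So $\beta$ is a marking.

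Put $c(x,y):=D_1(x,y)-D_2(\beta(x),\beta(y))$. By \eqref{eq:dL}, $c$ is locally constant, and by (G3) it vanishes near the diagonal. Extend it by $0$ on the diagonal.

We claim that, for either metric, $y\mapsto D(x,y)-D(x',y)$ extends to a $C^1$ function on $\Sc\setminus\{x,x'\}$. For $y\in\partial\wt M$, let $b_y(z)$ be the renormalized length of the ray from $z$ to $y$ (with a single term $\log\eps$). Then $\nabla b_y=-v_y$. For $\xi\neq x$, let $z_x(\xi)$ be the point at normalized time $0$ on the geodesic with incoming datum $(x,E_x^{-1}(\xi))$. It is a $C^1$ function of $\xi$, and $D(x,y)=b_y(z_x(y))$. Therefore
\[
D(x,y)-D(x',y)=\int_{z_x(y)}^{z_{x'}(y)}v_y^\flat ,
\]
the integral being taken along the geodesic segment. The right-hand side is $C^1$ on $\Sc\setminus\{x,x'\}$, as claimed.

Thus $y\mapsto c(x,y)-c(x',y)$ extends to a $C^1$ function on $\Sc_1$ which is locally constant on the dense set $\partial\wt M_1$. It is then constant. Evaluating at $y=x$ and $y=x'$ gives $-c(x',x)=c(x,x')$. Since $c$ is symmetric, $c=0$. \qed

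\section{End of the proof}\label{sec:end}

\subsection{The asymptotically hyperbolic case}

\begin{prop}\label{prop:iso}
Let $(M_1,g_1)$, $(M_2,g_2)$ be asymptotically hyperbolic surfaces with no conjugate points and hyperbolic trapped sets. Any marking $\beta$ identifying $D_1$ with $D_2$ extends to an equivariant isometry $\wt M_1\to\wt M_2$ which is a diffeomorphism up to the boundary.
\end{prop}

\begin{proof}
We identify the boundaries and the deck groups by $\beta$. By Lemma \ref{lem:DS} and (G4), the lifted scattering maps agree and $h^1_\rho-h^2_\rho=\OO(\rho^\infty)$. Let $\Gamma^+$ be the subgroup of orientation preserving deck transformations. For every subgroup $H\subset\Gamma^+$ of finite index, Proposition \ref{prop:conf} gives a conformal map $\Phi_H:\wt M_1/H\to\wt M_2/H$ induced by $\beta$ on the boundary.

Fix a component $\mathfrak b$ of $\partial\wt M_1$, and lift $\Phi_H$ so that it agrees with $\beta$ on $\mathfrak b$. Two holomorphic maps that agree on a boundary arc coincide, so this lift $\wt\Phi$ does not depend on $H$. For $y\in\partial\wt M_1$ we thus have $\wt\Phi(y)\in H\beta(y)$ for all $H$. The group $\Gamma^+$ acts freely, and it is a free group, hence residually finite. It follows that $\wt\Phi=\beta$ on all of $\partial\wt M_1$. By the same uniqueness property, $\wt\Phi$ is equivariant under the full deck group.

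We may now assume that $M_1=M_2=M$ and $g_2=e^{2\lambda}g_1$, with $\lambda=\OO(\rho^\infty)$, $\rho_2-\rho_1=\OO(\rho^\infty)$ and $D_1=D_2$. Let $\gamma$ be a non-trapped $g_1$-geodesic. By Lemma \ref{lem:D}(1), applied to a lift of $\gamma$,
\[
\int_\gamma(e^\lambda-1)\,dt=L_{g_2}(\gamma)-L_{g_1}(\gamma)\geq0 .
\]
Integrating with respect to $d\gamma$ gives $\int_M(e^\lambda-1)\,d\mathrm{vol}_{g_1}\geq0$. Exchanging the metrics gives $\int_M(e^{-\lambda}-1)e^{2\lambda}\,d\mathrm{vol}_{g_1}\geq0$. The sum of these two integrals is $-\int_M(e^\lambda-1)^2d\mathrm{vol}_{g_1}$, so $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:marked} and \ref{th:scat}]
For Theorem \ref{th:marked}, apply Proposition \ref{prop:iso} with $\beta=\mathrm{Id}$. The isometry descends to $M$. It is homotopic to the identity relative to $\partial M$, because $\ov M$ is aspherical and the lift fixes $\partial\wt M$ pointwise. For Theorem \ref{th:scat}, use the marking of Proposition \ref{prop:mark}.
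\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disk}]
On a disk without conjugate points all geodesics minimize, so none is trapped. The first case is thus contained in Theorem \ref{th:marked}.

Assume now that $g_1$ is simple. Then it has no conjugate points, and two boundary points are joined by a unique $g_1$-geodesic \cite[Section 5]{GGSU}. Given $(x,\eta)$, let $y=y^1_+(x,\eta)$. By Lemma \ref{lem:DS}(1) and uniqueness, a minimizing $g_2$-geodesic from $x$ to $y$ has incoming datum $(x,\eta)$. So every $g_2$-geodesic coming from the boundary escapes and minimizes. The vectors of $SM_{\eps_0}$ lying on such geodesics form an open set. This set is also closed, since the exit time is bounded by compactness. Hence all $g_2$-geodesics minimize, $g_2$ has no conjugate points, and the first case applies.
\end{proof}

\subsection{The compact case}

We reduce Corollary \ref{cor} to Theorem \ref{th:scat} by attaching funnels of very negative curvature, in the manner of Chen, Erchenko and Gogolev \cite{CEG}.

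\begin{proof}[Proof of Corollary \ref{cor}]
Call the surfaces $N_1,N_2$. By strict convexity and the first variation formula, the scattering map determines the distance between nearby boundary points. This in turn determines the Taylor series of the metric in boundary normal coordinates (\cite[Theorem 2.1]{LSU}, whose proof is local). We can therefore attach to both surfaces the same collar $[0,\infty)_s\times\partial N$, with metric $ds^2+f^2dy^2$, where $f$ solves $\partial_s^2f+Kf=0$ with the initial data of $N_i$. We choose $K$ with the prescribed Taylor series at $s=0$, and such that $K\leq C_1$ everywhere and $K=-k^2$ for $s\geq\delta$. Here $C_1\geq0$ is fixed, while $k$ and $\delta$ will be chosen below.

If $\delta$ is small, then $\partial_sf/f$ is positive, and it is bounded below on $[0,\delta]$ independently of $k$ and $\delta$. Along geodesics, $\ddot s=(\partial_sf/f)(1-\dot s^2)$. So a geodesic leaving $N_i$ never returns, and each passage through $\{0\leq s\leq\delta\}$ lasts at most $C\sqrt\delta$.

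Each $N_i$ lies in the interior of a surface of Anosov type \cite[Section 2]{Gu}. The compactness argument of Lemma \ref{lem:coer} thus gives $\II(\psi)\geq c\|\psi\|^2_{H^1}$ for $\psi\in H_0^1$ on segments of $N_i$. It follows that, for arbitrary boundary values,
\[
\int_a^b(\dot\psi^2-K\psi^2)\geq c'\int_a^b\psi^2-C_0\big(\psi(a)^2+\psi(b)^2\big).
\]
Indeed, for short segments this follows from the Poincar\'e inequality. For the others, subtract from $\psi$ a function with the same boundary values and $H^1$ norm at most $C(|\psi(a)|+|\psi(b)|)$.

On a half-geodesic in the collar, and for compactly supported $\psi$, we have $\int(\dot\psi^2+k^2\psi^2)\geq k\sup\psi^2$. Choose $k\geq4C_0$, and then $\delta$ so small that $(C_1+k^2)C\sqrt\delta\leq k/2$. On such a half-geodesic,
\[
\int(\dot\psi^2-K\psi^2)\geq\frac12\int(\dot\psi^2+k^2\psi^2)\geq C_0\sup\psi^2+\frac{k^2}4\int\psi^2 .
\]
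Adding these inequalities, we obtain $\II(\psi)\geq c''\|\psi\|^2_{L^2}$ for compactly supported $\psi$ on every geodesic of the extended surfaces. This excludes conjugate points. It also excludes a bounded Jacobi field $j\neq0$, because $\II(\vartheta(t/T)j)=\OO(1/T)$ for a cutoff $\vartheta$ as above.

For $s\geq\delta$ we have $f=a(y)e^{ks}+b(y)e^{-ks}$ with $a>0$. After multiplication by $k^2$, the extended metrics therefore take the form \eqref{eq:normal} with $\rho=e^{-ks}$. They are Anosov, and they have the same scattering map at infinity. Theorem \ref{th:scat} provides an isometry equal to the identity at infinity. This isometry preserves the coordinates \eqref{eq:normal}, which are determined by $h$. It is thus the identity near infinity, hence on the whole collar, and it restricts to the required isometry $N_1\to N_2$.
\end{proof}

\begin{thebibliography}{GGSU}

\bibitem[AL]{AL} S. Alexakis, M. Lassas, \textit{Lens rigidity in 2D: The reconstruction of a Riemann surface from its geodesic lengths}, arXiv:2510.27085.

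\bibitem[Ar]{Ar} R. Arens, \textit{The closed maximal ideals of algebras of functions holomorphic on a Riemann surface}, Rend. Circ. Mat. Palermo 7 (1958).

\bibitem[Be]{Be} M. Belishev, \textit{The Calderon problem for two-dimensional manifolds by the BC-method}, SIAM J. Math. Anal. 35 (2003).

\bibitem[CGL]{CGL} M. Ceki\'c, C. Guillarmou, T. Lefeuvre, \textit{Local lens rigidity for manifolds of Anosov type}, arXiv:2204.02476.

\bibitem[CEG]{CEG} D. Chen, A. Erchenko, A. Gogolev, \textit{Riemannian Anosov extension and applications}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[Cr]{Cr} C. Croke, \textit{Rigidity and the distance between boundary points}, J. Differential Geom. 33 (1991).

\bibitem[CH]{CH} C. Croke, P. Herreros, \textit{Lens rigidity with trapped geodesics in two dimensions}, Asian J. Math. 20 (2016).

\bibitem[Eb]{Eb} P. Eberlein, \textit{When is a geodesic flow of Anosov type? I}, J. Differential Geom. 8 (1973).

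\bibitem[EL]{EL} A. Erchenko, T. Lefeuvre, \textit{Marked boundary rigidity for surfaces of Anosov type}, arXiv:2305.06893.

\bibitem[FN]{FN} L. Funar, Y. Neretin, \textit{Diffeomorphisms groups of tame Cantor sets and Thompson-like groups}, arXiv:1411.4855.

\bibitem[GGSU]{GGSU} C. R. Graham, C. Guillarmou, P. Stefanov, G. Uhlmann, \textit{X-ray transform and boundary rigidity for asymptotically hyperbolic manifolds}, Ann. Inst. Fourier 69 (2019).

\bibitem[GGJ]{GGJ} Y. Guedes Bonthonneau, C. Guillarmou, M. J\'ez\'equel, \textit{Scattering rigidity for analytic metrics}, arXiv:2201.02100.

\bibitem[Gu]{Gu} C. Guillarmou, \textit{Lens rigidity for manifolds with hyperbolic trapped set}, J. Amer. Math. Soc. 30 (2017).

\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre, G. Paternain, \textit{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. 174 (2025).

\bibitem[GM]{GM} C. Guillarmou, M. Mazzucchelli, \textit{Marked boundary rigidity for surfaces}, Ergodic Theory Dynam. Systems 38 (2018).

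\bibitem[GK]{GK} V. Guillemin, D. Kazhdan, \textit{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

\bibitem[HP]{HP} M. Hirsch, C. Pugh, \textit{Smoothness of horocycle foliations}, J. Differential Geom. 10 (1975).

\bibitem[HM]{HM} T. Humbert, S. Mu\~noz-Thon, \textit{Boundary rigidity in a fixed conformal class for asymptotically hyperbolic manifolds}, arXiv:2606.25940.

\bibitem[Ko]{Ko} Yu. Kordyukov, \textit{$L^p$-theory of elliptic differential operators on manifolds of bounded geometry}, Acta Appl. Math. 23 (1991).

\bibitem[LSU]{LSU} M. Lassas, V. Sharafutdinov, G. Uhlmann, \textit{Semiglobal boundary rigidity for Riemannian metrics}, Math. Ann. 325 (2003).

\bibitem[Le]{Le} T. Lefeuvre, \textit{Boundary rigidity of negatively-curved asymptotically hyperbolic surfaces}, Comment. Math. Helv. 95 (2020).

\bibitem[Mu]{Mu} R. Mukhometov, \textit{The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry}, Dokl. Akad. Nauk SSSR 232 (1977).

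\bibitem[PSU]{PSU} G. Paternain, M. Salo, G. Uhlmann, \textit{Spectral rigidity and invariant distributions on Anosov surfaces}, J. Differential Geom. 98 (2014).

\bibitem[PU]{PU} L. Pestov, G. Uhlmann, \textit{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005).

\bibitem[Sh]{Sh} M. Shubin, \textit{Spectral theory of elliptic operators on non-compact manifolds}, Ast\'erisque 207 (1992).

\end{thebibliography}

\end{document}
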